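\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vt}{\vartheta}
\newcommand{\slides}{\rightsquigarrow}
\newcommand{\CPS}{B_{\mathrm{CPS}}}

\title[SYZ bases and nodal slides]{Complex Affine Structures of SYZ Fibrations of Del Pezzo and K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

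\begin{document}
\begin{abstract}
For nodal degenerations of del Pezzo pairs of every degree, and for all polarized type III degenerations of K3 surfaces, we show that the limit of the complex affine structures of the special Lagrangian fibrations is obtained from the dual intersection complex by sliding nodes along their invariant lines. For five reflexive polygons, including that of $\bP^2$, the limit is exactly the affine manifold of Carl--Pumperla--Siebert. In general the slides cannot be avoided.
\end{abstract}
\maketitle

\section{Introduction}

A maximal degeneration of Calabi--Yau manifolds gives rise to two integral affine manifolds with singularities. The first comes from the metric. Strominger--Yau--Zaslow \cite{SYZ} predict that the nearby fibres are fibred by special Lagrangian tori, and the periods of $\im\Omega$ then define the \emph{complex affine structure} on the base \cite{Hit}. The second is algebraic. It is the dual intersection complex of the central fibre, from which Kontsevich--Soibelman \cite{KS} and Gross--Siebert \cite{GS} build the mirror. A comparison of the two approaches has to begin with the following.

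\begin{conj}[{\cite[Conjecture 1.1]{LLL1}, cf.\ \cite{KS}}]\label{conj}
If the smooth fibres of a toric degeneration carry special Lagrangian fibrations, then their rescaled complex affine structures converge to the affine structure of the dual intersection complex.
\end{conj}

Collins--Jacob--Lin \cite{CJL1} constructed special Lagrangian fibrations on $Y\setminus D$, where $Y$ is a del Pezzo surface and $D$ is a smooth anticanonical curve. The relevant complexes are those of Carl--Pumperla--Siebert \cite{CPS}. Lau--Lee--Lin \cite{LLL1} proved the conjecture for $Y=\bP^2$; see also Bousseau \cite{Bou}. In \cite{LLL2} they let $D$ degenerate to an irreducible nodal curve, identified the limit as the base of a rational elliptic surface, and computed it for $\bP^1\times\bP^1$ and in degrees three and four. Their answers differ from the complexes of \cite{CPS}.

For K3 surfaces, the fibrations and their limit were obtained by Odaka--Oshima \cite{OO}. The limit was compared with the algebraic side for Kummer surfaces by Goto \cite{Go}, and for finite quotients of abelian varieties by Goto--Odaka \cite{GO}. Chakravarthy--Groman \cite{CG} have a comparison up to nodal slides for the symplectic affine structure of certain almost toric fibrations, which need not be special Lagrangian.

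The dual complex is not determined by the smooth fibres, since a flop moves a singular point along its invariant line. This is Symington's \emph{nodal slide} \cite{Sym}, called ``moving worms'' in \cite{KS}. We prove that for the surfaces below it is the only discrepancy in Conjecture \ref{conj}.

A \emph{nodal degeneration of del Pezzo pairs} is a smooth proper family $\mathcal Y$ over a disc, together with a smooth surface $\mathcal D\in|-K_{\mathcal Y}|$. We require that $Y_t$ is del Pezzo and $D_t$ is smooth for $t\ne0$, that $-K_{Y_0}$ is nef, and that $D_0$ is a singular nodal curve. Such degenerations exist in all ten families of del Pezzo surfaces. The associated complex $\CPS$ is described in \S\ref{sec:cps}. When $(Y_0,D_0)$ is toric, it is the dual intersection complex attached in \cite{CPS,Gr} to the reflexive polygon spanned by the fan of $Y_0$.

Throughout, $\Omega_t$ is normalized to have period $1$ on the vanishing torus. We write $B_t$ for the base of the special Lagrangian fibration with that fibre class, with its complex affine coordinates multiplied by $2\pi/|\log|t||$.

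\begin{thm}\label{thm:dP}
For every nodal degeneration of del Pezzo pairs, $B_t$ converges as $t\to0$. The limit $B_\infty$ is obtained from $\CPS$ by finitely many nodal slides.
\end{thm}

In fact Theorem \ref{thm:all} describes the base for every del Pezzo pair, without passing to a limit. When there is enough symmetry, we can also locate the nodes.

\begin{thm}\label{thm:regular}
Suppose that $(Y_0,D_0)$ is toric and that its reflexive polygon $P$ is linearly equivalent over $\R$ to a regular polygon. There are five such $P$, of degrees $9,8,6,4,3$. Then $B_\infty$ is isomorphic to $\CPS$, with the nodes on each side of $P$ placed at the midpoint of that side.
\end{thm}

Degree $9$ is the main theorem of \cite{LLL1}. Degree $8$ is $\bP^1\times\bP^1$; Remark \ref{rmk:LLL} explains why this is consistent with \cite{LLL2}. On the other hand, Proposition \ref{prop:counter} shows that Conjecture \ref{conj} fails without slides, even if the nodes may be placed anywhere in the interiors of the sides.

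\begin{thm}\label{thm:K3}
Let $\cX$ be a type III Kulikov model, or a toric degeneration with smooth K3 general fibre. Let $L$ be a relatively ample line bundle over the punctured disc, and give $X_t$ the Ricci-flat metric in $c_1(L)$. Then the limit of $B_t$ is obtained from the dual intersection complex of $X_0$ by finitely many nodal slides.
\end{thm}

For a Kulikov model, the singular vertices are first split into nodes in the standard way; see \S\ref{sec:kulikov}.

After hyperK\"ahler rotation, the complex affine structure is defined by the real part of a holomorphic $2$-form $\Theta$ on an elliptic surface. Our main tool, Theorem \ref{thm:slice}, says that up to slides it depends only on the class $[\re\Theta]$. We may therefore move $[\im\Theta]$ to a position where the base can be recognized. For del Pezzo surfaces we move it towards infinity; for local $\bP^2$ this is the change of phase studied in \cite{BDLP}. The proofs are completed by the classification theorems of Kasprzyk--Nill--Prince \cite{KNP} and Friedman--Scattone \cite{FS}, and by the monodromy theorem of Engel--Friedman \cite{EF}. We do not compute the lengths of the slides in general, and we do not treat degenerations of del Pezzo pairs other than those defined above.

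\subsection*{Outline of the paper}
Section \ref{sec:SYZ} reviews the hyperK\"ahler rotation and the periods of elliptic surfaces. Section \ref{sec:slides} proves Theorem \ref{thm:slice}. Section \ref{sec:dP} treats del Pezzo surfaces and Section \ref{sec:K3} treats K3 surfaces. Two local period computations are deferred to Appendix \ref{app}.

\section{SYZ Fibrations and Elliptic Surfaces}\label{sec:SYZ}

We consider elliptic fibrations $\pi\colon S\to B$ with a nowhere vanishing holomorphic $2$-form $\Theta$, of two kinds.
\begin{itemize}
\item[(R)] $S$ is the complement of an $I_d$ fibre, $d\geq1$, in a rational elliptic surface, $B=\C$, and $\Theta$ has simple poles along that fibre.
\item[(K)] $S$ is an elliptic K3 surface with a section, and $B=\bP^1$.
\end{itemize}
Integrating $\Theta$ over a $1$-cycle $\gamma$ in the smooth fibres gives a local holomorphic $1$-form $\theta_\gamma$ on $B$. The functions $x_\gamma$ with $\dd x_\gamma=\re\theta_\gamma$ define an integral affine structure off the discriminant. We fix signs so that one may take $x_\gamma=\int_\gamma\kappa$ wherever $\re\Theta=\dd\kappa$.

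Let $(X,\omega,\Omega)$ be a Ricci-flat surface, scaled so that $\omega^2=(\im\Omega)^2$. A special Lagrangian fibration on $X$ is holomorphic for the complex structure whose holomorphic $2$-form is
\begin{equation}\label{eq:rot}
\Theta=\im\Omega+i\omega ,
\end{equation}
and its complex affine structure is the affine structure just defined.

\begin{thm}[\cite{CJL1,CJL2}; see {\cite[\S2]{LLL1}}]\label{thm:CJL}
Let $Y$ be a del Pezzo surface of degree $d$, let $D\in|-K_Y|$ be smooth, and let $F\in H_2(Y\setminus D,\Z)$ be the tube over a primitive class in $H_1(D,\Z)$. Let $\Omega$ have a simple pole along $D$ and satisfy $\int_F\Omega=1$, and let $\omega$ be the exact Tian--Yau metric. Then $Y\setminus D$ has a special Lagrangian fibration with fibre class $F$, and its rotation \eqref{eq:rot} is of type {\rm(R)}.
\end{thm}

Write $F$ for the fibre class of $S$. In case (K), put $H=F^\perp/\Z F$, the even unimodular lattice of signature $(2,18)$, and
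\[
\cP=\{\vt\in H\otimes\C:\vt^2=0,\ \vt\cdot\bar\vt>0\}.
\]
In case (R), put $H=H_2(S,\Z)/\Z F$. The radical of its intersection form is generated by the torus $T$ at a node of the $I_d$ fibre, and we put
\[
\cP=\{\vt\in\operatorname{Hom}(H,\C):\vt(T)\ne0\}.
\]
There are ten deformation types in case (R) \cite[\S9]{Fr2}. They are distinguished by $\bar H=H/\Z T$, which up to sign is one of
\[
E_8,\quad E_7,\quad E_6,\quad D_5,\quad A_4,\quad A_2\oplus A_1,\quad
\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right),\quad A_1,\quad\langle8\rangle,\quad0 .
\]
In both cases the \emph{period} $[\Theta]$ lies in $\cP$. Isomorphisms of affine surfaces are allowed to reverse orientation.

\begin{prop}\label{prop:torelli}
For each of these lattices $H$ and each $\vt\in\cP$, there is a pair $(S_\vt,\Theta_\vt)$ with period $\vt$. Locally on $\cP$ these form holomorphic families. Denote the base of $S_\vt$ by $B(\vt)$. If the lattice and period of $(S,\Theta)$ are isomorphic to $(H,\vt)$, then its base is isomorphic to $B(\vt)$ or to $B(\bar\vt)$. In case {\rm(K)}, $B(\vt)\cong B(\bar\vt)$.
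\end{prop}

\begin{proof}
The affine structure is unchanged by complex conjugation and by $\Theta\mapsto-\Theta$. So case (K) follows from the Torelli theorem and the surjectivity of the period map.

In case (R), $\phi_\vt=\exp(2\pi i\,\vt/\vt(T))\in\operatorname{Hom}(\bar H,\C^*)$ is the period point of the compactified pair, and $\vt(T)$ fixes the scale of $\Theta$. In \cite{GHK2} a family realizing all period points is built by blowing up boundary points of a toric surface. Every pair of the given deformation type occurs in it, and period points related by the Weyl group give isomorphic pairs. Conjugating the centres of the blow-ups conjugates the period point.

It remains to compare $\vt$ with $\vt'=\vt\circ\mu$ for an isometry $\mu$ of $H$. We may assume $\mu T=T$. For each lattice in the list, $\mu$ acts on $\bar H$ as $\pm w$, where $w$ is a product of reflections in roots. For the sign $+$ we get $S_{\vt'}\cong S_\vt$. For the sign $-$ we have $\phi_{\vt'}=\overline{\phi_{\bar\vt}}\circ w$, so $S_{\vt'}$ is the complex conjugate of $S_{\bar\vt}$.
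\end{proof}

As in \cite{LLL2}, limits of SYZ bases are taken through the periods of their rotations. If $\vt_t\to\vt$ in $\cP$, the singular points of $B(\vt_t)$ converge to those of $B(\vt)$, and the affine charts converge smoothly away from them.

\section{Nodal Slides and Periods}\label{sec:slides}

\subsection{Slides}
Let $\sigma$ be an oriented straight segment or ray in an affine surface, given in a chart by a point $p$ and a primitive integral direction $v$. To \emph{shear along $\sigma$} is to compose the charts at its interior points with
\begin{equation}\label{eq:shear}
x\longmapsto x+\max\{0,\det(v,x-p)\}\,v .
\end{equation}
Shearing along the reverse of $\sigma$ undoes this. Let $C(v_1,\dots,v_k)$ be the plane sheared along the rays $\R_{\ge0}v_i$. A point modelled on the origin of $C(v,\dots,v)$ is a \emph{node} of multiplicity $k$, with \emph{invariant line} $\R v$. The point under an $I_k$ fibre is such a node \cite{Sym}. A surface is \emph{nodal} if all its singular points are nodes.

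\begin{definition}
Let $\sigma$ be an embedded segment from a point $q$ to a node $p$, lying on the invariant line of $p$ and with no singular point in its interior. Shearing along $\sigma$ is a \emph{nodal slide}. It moves one unit of multiplicity from $p$ to $q$. We write $B\slides B'$ if $B$ is nodal and finitely many slides turn it into a surface isomorphic to $B'$. We write $B\sim B'$ if this can be done through nodal surfaces.
\end{definition}

The relation $\sim$ is an equivalence relation. A \emph{splitting} of a point modelled on $C(v_1,\dots,v_k)$ is obtained by shearing along short initial segments of the rays, oriented inwards. It replaces the point by nodes, and sliding them back recovers the point.

\begin{lem}\label{lem:cusp}
If $e_1,e_2$ is a basis of $\Z^2$, any two splittings of $C(e_1,e_2)$ into two nodes are related by slides through nodal surfaces, supported near the origin.
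\end{lem}

\begin{proof}
The vectors $(\rho_1,\dots,\rho_5)=(e_1,e_2,-e_1,-e_1-e_2,-e_2)$ satisfy $\rho_{j-1}+\rho_{j+1}=\rho_j$ in the sheared charts. So the cone is glued from five equilateral sectors. The $\rho_j$ are intrinsic, being the shortest integral vectors for the monodromy invariant metric. The monodromy of $C(v,w)$ has trace $2-\det(v,w)^2$, so in any presentation of our cone as $C(v,w)$ the pair $v,w$ is a basis. Hence every splitting is along some pair $\rho_j,\rho_{j+1}$. Sliding the node on $\rho_j$ through the origin gives the splitting along $\rho_{j+1},\rho_{j+2}$.
\end{proof}

\subsection{Cones and ends}
Suppose that $\re\Theta=\dd\kappa$ over an open subset of $B$. The \emph{radiant field} of $\kappa$ is the vector field $E$ defined off the discriminant by $\dd x_\gamma(E)=\int_\gamma\kappa$. In the charts $x_\gamma=\int_\gamma\kappa$, its time $s$ flow is multiplication by $e^s$.

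For $c\in\R$, put
\begin{equation}\label{eq:g}
g(x,y)=\bigl(x+c,\ y+d\,(x+c/2)\bigr),\qquad h(x,y)=d\,x^2-2cy .
\end{equation}
Then $h\circ g=h$. If $c\ne0$, the quotient $Z=\R^2/\langle g\rangle$ is a cylinder and $h\colon Z\to\R$ is a circle bundle. Suppose that an affine plane with singularities has holonomy $g$ at infinity, with $c\neq0$. The complement of any disc containing the singular points then has a developing map to $Z$. We call the end \emph{standard} if $h\to+\infty$ along it.

\begin{lem}\label{lem:local}
{\rm(i)} Let $t$ be a holomorphic coordinate centred at $p\in B$. Near $p$, the form $\re\Theta$ has a primitive whose radiant field $E_p$ satisfies $\dd t(E_p)=(b+o(1))\,t$ with $b>0$.

{\rm(ii)} In case {\rm(R)}, let $A=\vt(T)$. There are a coordinate $t$ at $\infty$ and integral affine coordinates $x,y$ such that, for $\zeta=\log t/2\pi i$ with bounded real part,
\[
x=\re(A\zeta)+O(|t|),\qquad y=\tfrac d2\re(A\zeta^2)+O(|t\zeta|).
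\]
The holonomy is $g$ with $c=\re A$, and the end is standard if $c\ne0$.
\end{lem}

The proof is given in Appendix \ref{app}.

Call a closed disc with a radiant field \emph{conical} if the field points outwards on the boundary, all backward trajectories tend to one point, and no other point is singular. An affine isomorphism between neighbourhoods of the boundaries of two conical discs that matches the fields extends over the discs, by conjugating with the flows.

\begin{lem}\label{lem:cone}
Let $\re\Theta=\dd\kappa$ over a neighbourhood of a closed disc $\Delta\subset B$, and suppose that $E$ points outwards along $\partial\Delta$. Then all backward trajectories in $\Delta$ tend to a single point $o$. Every other singular point in $\Delta$ is a node, and its trajectory runs along its invariant line. Sliding these nodes to $o$ makes $\Delta$ conical.
\end{lem}

\begin{proof}
Near any $p\in\Delta$, the difference $E-E_p$ is a parallel vector field. Call $p$ a centre if it vanishes. By Lemma \ref{lem:local}, a centre attracts all nearby backward trajectories. If a singular point $p$ is not a centre, its monodromy has an invariant vector, so the fibre is of type $I_k$. In the model $C(v,\dots,v)$, the field $E$ is then the Euler field about a nonzero point of $\R v$. Thus $E$ generates a continuous flow whose fixed points are exactly the centres.

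This flow multiplies affine area by $e^{2s}$. It has no closed orbit, since such an orbit would bound an invariant disc of finite positive area. By the Poincar\'e--Bendixson theorem for continuous planar flows, every backward trajectory tends to a centre. The basins of the centres are disjoint open sets covering $\Delta$, so there is exactly one centre. Finally, the map \eqref{eq:shear} commutes with dilations about points of its line, so shearing along trajectories preserves $E$.
\end{proof}

\begin{lem}\label{lem:end}
Let $B$ have a standard end, and let $K$ be a closed disc whose interior contains the singular points. If the developing map to $Z$ is injective on $\partial K$, it maps $B\setminus K$ isomorphically onto the side of the image curve on which $h$ is unbounded above. The hypothesis holds if $\partial K$ is a level curve of $h$.
\end{lem}

\begin{proof}
On the closure of $B\setminus K$, the map is a proper local homeomorphism. The number of preimages is constant on each side of the image curve and jumps by one across it. It is zero where $h\ll0$. This proves the first claim. A level curve $\partial K$ covers a level circle in $Z$, with degree one because its holonomy is $g$.
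\end{proof}

\subsection{Varying the imaginary part of the period}
Let $\eta\in\operatorname{Hom}(H,\R)$ satisfy $\eta(T)\ne0$ in case (R) and $\eta^2>0$ in case (K). Put $\cP_\eta=\{\vt\in\cP:\re\vt=\eta\}$.

\begin{lem}\label{lem:rigid}
Let $\vt_0\in\cP_\eta$, and let $\Delta_j$ be small discs about the singular points $p_j$ of $B(\vt_0)$. For $\vt\in\cP_\eta$ close to $\vt_0$, Lemma \ref{lem:cone} applies to each $\Delta_j\subset B(\vt)$. The slides described there turn $B(\vt)$ into a surface isomorphic to $B(\vt_0)$.
\end{lem}

\begin{proof}
Let $K=B$ in case (K). In case (R), let $K$ be the disc bounded by a high level curve of $h$ in $B(\vt_0)$. Put $K'=K\setminus\bigcup\operatorname{int}\Delta_j$. Trivialize the family $S_\vt$ smoothly over a neighbourhood of $K$, compatibly with the projections over a neighbourhood of $K'$. The class of $\re\Theta_\vt$ is constant, so
\[
\re\Theta_\vt=\re\Theta_{\vt_0}+\dd\alpha,\qquad \alpha\to0\text{ smoothly as }\vt\to\vt_0 .
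\]
If $x_\gamma$ are affine coordinates for $B(\vt_0)$, then $x_\gamma+\int_\gamma\alpha$ are affine coordinates for $B(\vt)$. The equations
\[
x_\gamma\circ\Phi=x_\gamma+\int_\gamma\alpha
\]
do not depend on the chart. They define an affine map $\Phi$ from a neighbourhood of $K'$ in $B(\vt)$ to $B(\vt_0)$. It is $C^1$-close to the inclusion, hence an embedding.

Let $\kappa_j$ be a primitive of $\re\Theta_{\vt_0}$ over $\Delta_j$ with radiant field $E_{p_j}$. Then $\kappa_j+\alpha$ is a primitive of $\re\Theta_\vt$, and near $\partial\Delta_j$ the map $\Phi$ takes its radiant field to $E_{p_j}$. In particular that field points outwards. After the slides of Lemma \ref{lem:cone}, both $\Delta_j$ and the disc bounded by $\Phi(\partial\Delta_j)$ are conical, so $\Phi$ extends over $\Delta_j$.

In case (R), the two ends have the same holonomy, because $\Phi$ identifies annuli parallel to $\partial K$. Lemma \ref{lem:end} extends $\Phi$ over the end.
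\end{proof}

\begin{lem}\label{lem:codim}
Let $Z_1\subset\cP$ be the locus where $S_\vt$ has a singular fibre not of type $I_1$. Let $Z_2$ be the locus where it has one not of type $I_k$ or $II$. Then $Z_j$ is a $\C^*$-invariant analytic subset of codimension at least $j$.
\end{lem}

\begin{proof}
Both loci are given by vanishing conditions on the Weierstrass coefficients and the discriminant. The period vanishes on fibre components. So, outside a set of codimension two, $S_\vt$ has at most one reducible fibre, and it is of type $I_2$ or $III$. Suppose the compact surface has Euler number $12\chi$ and $s$ singular fibres, of which $a$ are of type $II$ and $b$ are of type $III$.

If the $J$-invariant is constant, we have a K3 surface with twelve fibres of type $II$, and these have only $9$ moduli. Otherwise $J$ has degree $n=12\chi-2a-3b$. It has at most $a+(n-a)/3$ zeros, at most $b+(n-b)/2$ points over $1728$, and $s-a-b$ poles. By Riemann--Hurwitz it has at most $s-2\chi-2$ other critical values.

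Since there are no starred fibres, $J$ determines the surface, so there are at most $s-2\chi-2$ moduli. This number equals $\dim\cP/\C^*$ if all singular fibres of $S_\vt$ are of type $I_1$. It drops by one for each fibre $I_2$ or $II$, and by two for a fibre $III$. A surface has only countably many markings, so the lemma follows.
\end{proof}

\begin{thm}\label{thm:slice}
The set $\cP_\eta\setminus Z_1$ is dense in $\cP_\eta$. If $\vt,\vt'\in\cP_\eta$ and $B(\vt)$ is nodal, then $B(\vt)\slides B(\vt')$. If both are nodal, then $B(\vt)\sim B(\vt')$.
\end{thm}

\begin{proof}
In case (R), $\cP_\eta$ is a real affine space, totally real of maximal dimension in $\cP$. In case (K), it is a hyperboloid in $\eta^\perp$ whose two sheets are exchanged by conjugation. By Proposition \ref{prop:torelli} we may restrict to one sheet. This sheet has dimension $18$ and embeds in $\cP/\C^*$ as a totally real submanifold. Indeed, it is fixed by conjugation composed with the reflection in $\eta$.

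A complex analytic set of codimension $j$ meets a real analytic totally real submanifold of maximal dimension in real codimension at least $j$. Hence $\cP_\eta\setminus Z_1$ is dense, and the complement of $Z_2$ in our affine space or sheet is connected.

Let $\vt_0\notin Z_2$, and apply Lemma \ref{lem:rigid} to a nearby nodal $B(\vt)$. Near an $I_k$ fibre of $S_{\vt_0}$, all vanishing cycles agree up to sign, so the slides there pass through nodal surfaces. Near a fibre of type $II$, two nodes collide. The resulting monodromy has trace $1$, so the point is modelled on $C(e_1,e_2)$. Thus $B(\vt)$ is equivalent to a splitting of $B(\vt_0)$ at its points of type $II$. By Lemma \ref{lem:cusp}, all nodal $B(\vt)$ with $\vt$ near $\vt_0$ are equivalent.

Connectedness and density now give the last assertion. For arbitrary $\vt'$, apply Lemma \ref{lem:rigid} with $\vt_0=\vt'$ to a nearby point outside $Z_1$.
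\end{proof}

\section{Comparison of the Affine Structures for Del Pezzo Surfaces}\label{sec:dP}

\subsection{The dual intersection complex}\label{sec:cps}
Fix a nodal degeneration. Write $D_0=D^1+\dots+D^r$ in cyclic order and put $d_k=D_0\cdot D^k\ge0$, so that $\sum d_k=d$. Following \cite[\S1]{GHK1}, glue $r$ unimodular sectors $\sigma_k=\R_{\ge0}u_k+\R_{\ge0}u_{k+1}$ into a cone $C$ by the rule
\[
u_{k-1}+u_{k+1}=(2-d_k)u_k .
\]
The pair $(Y_0,D_0)$ has a \emph{toric model}: after blowing up nodes of $D_0$, it is obtained from a toric pair by blowing up smooth boundary points. If these lie on the divisors with rays $w_1,\dots,w_s$, then $C\cong C(w_1,\dots,w_s)$.

Let $P\subset C$ be the union of the triangles $\operatorname{Conv}\{0,u_k,u_{k+1}\}$. Its edges are $e_k=[u_k,u_{k+1}]$, with directions $v_k=u_{k+1}-u_k$. Attach the half-strips $e_k\times\R_{\ge0}$ to $P$ and to one another. The chart at $u_k$ extends that of $P$ and sends the unbounded direction of both adjacent strips to $u_k$. It is used up to the midpoints of $e_{k-1}$ and $e_k$. Since $u_{k+1}=u_k+v_k$, the midpoint of $e_k$ is a simple node with invariant direction $v_k$. Finally, split the origin along the rays $w_j$. The resulting nodal plane is $\CPS$.

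If $(Y_0,D_0)$ is toric, then $s=0$, the polygon $P\subset\R^2$ is reflexive, and this is the construction of \cite{CPS,Gr}. For $\bP^2$ it is the manifold of \cite[\S3.1]{LLL1}.

\subsection{A normal form}
\mbox{}\smallskip

\noindent{\bf (A) Periods of a nodal plane.}
Join a regular point $b$ of a nodal plane $B$ to its nodes $p_1,\dots,p_n$, counted with multiplicity, by non-crossing paths. Develop along these paths, let $\nu_j$ be a primitive invariant vector at $p_j$, and put $a_j=\det(p_j-b,\nu_j)$. Let $X_B$ be the Lefschetz fibration over the disc with fibre $\R^2/\Z^2$ and vanishing cycles $\nu_j$. Define
\[
H_B=H_2(X_B,\Z)/\Z F=\Bigl\{m\in\Z^n:\sum m_j\nu_j=0\Bigr\},\qquad \eta_B(m)=\sum m_ja_j .
\]
Thus $\eta_B$ is, up to sign, the symplectic class of the almost toric manifold over $B$. The isomorphism class of $(H_B,\eta_B)$, including the intersection form, is preserved by $\sim$, because a slide keeps each invariant line fixed. For nodal $B(\vt)$ it is $(H,\re\vt)$, since the $a_j$ are the integrals of $\re\Theta$ over the thimbles.

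\smallskip
\noindent{\bf (B) Eigenray diagrams.}
A \emph{seed} is a tuple $\nu=(\nu_1,\dots,\nu_n)$ of primitive vectors. Given $a\in\R^n$, choose points $p_j$ with $\det(p_j,\nu_j)=a_j$ so that any two of the rays $p_j+\R_{\ge0}\nu_j$ are disjoint or collinear. Let $R(\nu,a)$ be the plane sheared along these rays. These are the eigenray diagrams of \cite{GV}.

Sliding the nodes outwards shows that $R(\nu,a)$ is well defined up to $\sim$. Its lattice $H(\nu)$ does not depend on $a$, and we denote its period by $\eta_a$. Note that $\eta_a$ determines $a$ up to a translation of the plane.

Call $\nu$ \emph{positive} if there is a positive function $x$ on $C(\nu)\setminus\{0\}$ that is homogeneous of degree one and affine, with primitive integral differential.

\begin{lem}\label{lem:mutation}
The positive seeds fall into at most ten classes with the following property. If $\nu$ and $\nu'$ are in the same class, then for every $a$ there is an $a'$ with $R(\nu,a)\sim R(\nu',a')$.
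\end{lem}

\begin{proof}
Regard $x$ as a piecewise linear function on $\R^2$. Across the ray of a vector $v$ that occurs $k$ times in $\nu$, its linear part $u$ changes to $u+k\,u(v)\det(v,\cdot)$. Since $u(v)>0$, the function $x$ is the support function of a convex polygon with primitive vertices and with the origin in its interior. The side with outer normal $v$ has lattice height $u(v)$ and lattice length $k\,u(v)$. This is by definition a $T$-polygon, and it determines $\nu$.

By \cite{KNP} (see also \cite{Lutz}), the $T$-polygons form exactly ten classes under mutation and $\mathrm{GL}_2(\Z)$. Mutations are generated by the following step: transport $x$ by the map \eqref{eq:shear}, with $p=0$ and $v=\nu_k$. It replaces $\nu_k$ by $-\nu_k$, and every other $\nu_j$ by $\nu_j+\max\{0,\det(\nu_k,\nu_j)\}\nu_k$.

To realize this step on $R(\nu,a)$, slide nodes outwards until no ray crosses the line $p_k+\R\nu_k$. Then apply the map \eqref{eq:shear} for this line to the whole plane. This identifies the diagram with a diagram for the mutated seed.
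\end{proof}

\noindent{\bf (C) Bases of elliptic surfaces.}

\begin{prop}\label{prop:normal}
For each lattice $H$ of type {\rm(R)}, there are a positive seed $\nu^H$ and an isometry $H(\nu^H)\cong H$ with the following property. Whenever $\eta_a(T)\ne0$, we have $R(\nu^H,a)\sim B(\vt)$ for some $\vt\in\cP_{\eta_a}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:codim}, there is a real $\xi$ with $i\xi\in\cP\setminus Z_1$. On $S_{i\xi}$ the form $\re\Theta$ is exact, so $B^0=B(i\xi)$ has a global radiant field $E$. In Lemma \ref{lem:local}(ii) we have $c=0$. Hence $x$ is single valued near infinity and, after a change of sign, tends to $+\infty$. The holonomy takes $y$ to $y+d\cdot x$, and $E$ is single valued. Since $\dd y(E)-y$ is constant, this forces $\dd x(E)=x$. Thus $E$ is complete and points outwards along the high level curves of $x$.

Apply Lemma \ref{lem:cone}. For each node other than $o$, take the part of its trajectory beyond the node. If $o$ is a node, take also one half of its invariant line. Shearing along the reverses of these rays removes all singular points and preserves $E$. The flow then identifies the resulting surface with $\R^2$. So $B^0=R(\nu,0)$ for a seed $\nu=\nu^H$, and the function $x$ shows that $\nu$ is positive. This also identifies $H(\nu)$ with $H$.

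Now fix $\eta$ with $\eta(T)\ne0$, and put $B^\epsilon=B(\epsilon\eta+i\xi)$ for small $\epsilon>0$. Its nodes are simple and vary continuously with $\epsilon$. Choose developing maps continuously in $\epsilon$. Let $p_j^\epsilon\in\R^2$ be the developed position of the $j$th node, along a path that avoids the rays. Let $R^\epsilon$ be the plane sheared along the rays $p_j^\epsilon+\R_{\ge0}\nu_j$.

The holonomy around a node is the shear fixing its invariant line. So $B^\epsilon$ and $R^\epsilon$ are two deformations of $B^0$ with the same holonomy. By the Ehresmann--Thurston theorem \cite[\S I.1.7]{CEG}, a small deformation of an affine structure near a compact surface with boundary is determined by its holonomy. We apply this to the disc bounded by $\{x=N\}$, with $N$ large and with small discs about the nodes removed. For small $\epsilon$ we get an affine embedding of this part of $B^\epsilon$ into $R^\epsilon$, close to the identity and commuting with the developing maps. At the $j$th node it takes the field of Lemma \ref{lem:local}(i) to the Euler field about $p_j^\epsilon$. It therefore extends over the small discs, which are conical.

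Both surfaces have holonomy \eqref{eq:g} at infinity, with $c=\pm\epsilon\eta(T)\ne0$. The end of $R^\epsilon$ is standard. Indeed, between consecutive rays, $x$ and $y$ are affine functions of $p\in\R^2$ whose linear parts do not depend on $\epsilon$. By positivity, $x\ge c_1|p|-c_2$ with $c_1>0$, while $y=O(|p|)$. So $h\to+\infty$.

As $\epsilon\to0$, the function $h$ tends to $d\cdot x^2$ in $C^1$ on compact sets. It therefore has a closed level curve near $\{x=N-1\}$. Lemma \ref{lem:end} now gives $B^\epsilon\cong R^\epsilon$. After scaling, $B(\eta+i\xi/\epsilon)$ is a diagram with seed $\nu$ and period $\eta$.
\end{proof}

\begin{thm}\label{thm:all}
Let $(S,\Theta)$ be of type {\rm(R)}, with base $B$ and lattice $H$. If $\nu$ is a positive seed and $(H(\nu),\eta_a)\cong(H,[\re\Theta])$, then $R(\nu,a)\slides B$. Such $\nu$ and $a$ always exist. In particular, this describes the complex affine structure of every fibration in Theorem \ref{thm:CJL}, up to slides, in terms of $[\im\Omega]$.
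\end{thm}

\begin{proof}
Existence is contained in Proposition \ref{prop:normal}. The ten seeds $\nu^H$ have non-isometric lattices, so they represent all the classes of Lemma \ref{lem:mutation}. Hence $R(\nu,a)\sim R(\nu^H,a')$ for some $a'$ with $(H,\eta_{a'})\cong(H,[\re\Theta])$. By Proposition \ref{prop:torelli}, $B\cong B(\vt')$ for some $\vt'\in\cP_{\eta_{a'}}$. Now apply Proposition \ref{prop:normal} and Theorem \ref{thm:slice}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dP}}

\begin{lem}\label{lem:cps}
We have $\CPS\sim R(\nu,a)$ for a positive seed $\nu$.
\end{lem}

\begin{proof}
On the union of the strips, let $\dd x$ be the parallel covector that vanishes on the unbounded direction and equals $1$ on every $v_k$. Since $v_k-v_{k-1}=-d_ku_k$, this union develops onto the region above the graph of a concave piecewise linear function.

Prolong $e_k$ from its midpoint in the direction $v_k$ to a ray $\rho_k$. It follows $\partial P$ up to the first $u_j$ with $d_j>0$, and there it leaves $P$ for good. These rays cut the exterior of $P$ into the wedges
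\[
W_j=u_j+\R_{\ge0}v_{j-1}+\R_{\ge0}v_j,\qquad d_j>0 .
\]
In the cone $C$, the corresponding rays leave $P$ at $u_j$ in the direction $v_{j-1}=u_{j+1}+(d_j-1)u_j$. So they stay in $\sigma_j$, and they cut $C\setminus P$ into the same wedges. The gluing along a ray is determined by its germ at $u_j$. Therefore shearing $\CPS$ along the reverses of all the $\rho_k$, which removes the nodes on $\partial P$, gives $C$ with its origin split.

In other words, $\CPS$ is the plane sheared first along rays contained in the $\R_{>0}w_j$ and then along the $\rho_k$. Each $\rho_k$ crosses the former rays finitely often. Slide its node beyond the last crossing. The result is an eigenray diagram. Its seed is positive, because $\dd x$ is primitive and is positive on every asymptotic direction of every $W_j$.
\end{proof}

\begin{lem}\label{lem:period}
Put $X_t=Y_t\setminus D_t$. For small $t$ with $|\arg t|\le\pi$, there are isometries $H_2(X_t,\Z)/\Z F\cong H_{\CPS}$ under which
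\[
\eta_t:=\frac{2\pi}{|\log|t||}\,[\im\Omega_t]\longrightarrow\eta_{\CPS}\qquad(t\to0).
\]
Moreover $\eta_{\CPS}(T)=\pm r$.
\end{lem}

\begin{proof}
We use the topological description of almost toric blow-ups and nodal trades \cite{Sym}; compare \cite{Aur}. Let $U$ be the complement of a neighbourhood of $D_0$ in $Y_0$. The toric model presents $U$ as a trivial torus fibration over a disc, with a Lefschetz handle attached along $w_j$ over the boundary point in the direction $w_j$. We embed $U$ in $X_t$, smoothly in $t$.

At the node $D^k\cap D^{k+1}$ there are fibre coordinates $z,z'$ with $\mathcal D=\{zz'=t\}$, where $z$ and $z'$ cut out the branches $D^k$ and $D^{k+1}$ for $t=0$. The manifold $X_t$ is obtained from $U$ by attaching one Lefschetz handle for each node, with core
\[
\Gamma_k=\{z'=-\bar z\,t/|t|,\ |z|\le\varepsilon\}.
\]
Its boundary lies in the torus $|z|=|z'|=\varepsilon$, which is the fibre in the direction $u_k+u_{k+1}$. We orient $\Gamma_k$ so that its boundary has class $u_{k+1}-u_k=v_k$.

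These vanishing cycles, with their cyclic order, are those of $\CPS$ for the radial paths from the origin. (If two paths coincide, perturb them in the same way on both sides.) This gives the isometry. The numbers $a_j$ of {\bf(A)} are $0$ for the $w_j$, and $\det(u_k,v_k)=1$ for the $v_k$.

A class in which $v_k$ has coefficient $m_k$ is represented by $\sum m_k\Gamma_k$ plus a chain that stays away from $D_0$. The integral of $\Omega_t$ over that chain is bounded. Near the node,
\[
\Omega_t=\frac{f(z,z',t)}{(2\pi i)^2}\,\frac{\dd z\wedge\dd z'}{zz'-t},\qquad f(0)=\pm1,
\]
and the sign is independent of $k$ by the residue theorem on the curves $D^k$. Hence
\[
\int_{\Gamma_k}\Omega_t=\pm\frac1{4\pi^2}\int_{|z|\le\varepsilon}\frac{\dd z\wedge\dd\bar z}{|z|^2+|t|}+O(1)=\pm\frac{i}{2\pi}\log|t|+O(1),
\]
with a common sign for all $k$. After replacing the isometry by its negative if necessary, $\eta_t$ tends to $\sum m_k$, which is $\eta_{\CPS}$.

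Finally, $T$ is the tube over a cycle of $D_t$ that crosses the vanishing cycle once. Its period is $\pm r\log t/2\pi i+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dP}]
The Tian--Yau form is exact, so the rescaled rotation \eqref{eq:rot} has the real period $\eta_t$. By Proposition \ref{prop:torelli}, $B_t\cong B(\eta_t)$. By Lemma \ref{lem:period}, $\eta_t$ converges in $\cP$, and
\begin{equation}\label{eq:limit}
B_\infty=B(\eta_{\CPS}).
\end{equation}
Lemma \ref{lem:cps} and Theorem \ref{thm:all} give $\CPS\slides B_\infty$.
\end{proof}

\subsection{The positions of the nodes}
As in \cite{LLL1}, we use the fact that the fixed curve of a reflection is straight.

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $P$ have $m$ sides, each of lattice length $k$, so that $r=mk$. Consider the following elliptic surfaces over the $q$-line.
\[
\begin{array}{c|c|l|l}
d&(m,k)&\text{equation}&\text{discriminant}\\\hline
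9&(3,1)&w^2+qzw+w=z^3&q^3-27\\
8&(4,1)&w^2+qzw=z^3+z&q^4-64\\
6&(6,1)&w^2+qzw=z^3-1&q^6-432\\
4&(4,2)&w^2+qzw=z^3-4z-q^2&(q^4-64)^2\\
3&(3,3)&w^2+qzw+w=z^3-5qz-q^3-7&(q^3-27)^3
\end{array}
\]
Each has an $I_d$ fibre at infinity and $m$ fibres of type $I_k$, one of them over a point $q_0>0$. Write the equation as $f=0$ and put $\Theta=(2\pi i)^{-2}\,\dd q\wedge\dd z/\partial_wf$. Its period $\vt$ has $\vt(T)=\pm1$.

For $\varrho^m=1$, the map $(q,z,w)\mapsto(\varrho q,\varrho^2z,\varrho^3w)$ preserves $\Theta$. So all thimbles along the radial segments from $0$ have the same period up to sign. Every period of $\Theta$ is an integer multiple of this number, and $\vt(T)=\pm1$. Hence $\vt$ is real.

Complex conjugation preserves $\re\Theta$. So the dihedral group $G$ of order $2m$ acts on $B(\vt)$ by affine automorphisms. The three sides $[0,q_0]$, $[q_0,\infty)$ and $e^{i\pi/m}[0,\infty)$ of the sector $0\le\arg q\le\pi/m$ are fixed by reflections, and so are straight.

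By Lemma \ref{lem:local}(ii), the developing map of this sector is proper, $x$ is bounded on it, and $y$ tends to infinity with a fixed sign. The two unbounded sides therefore develop to rays with the same primitive direction $u$, at lattice distance $1/2m$. The developing map is injective on the boundary. Counting preimages as in Lemma \ref{lem:end}, we see that it maps the sector isomorphically onto a half-strip.

Develop $q=0$ to the origin, so that $G\subset\mathrm{GL}_2(\Z)$. Let $u'$ be the image of $u$ under conjugation. The point $q_0$ develops to $p=b(u+u')/2$ for some $b>0$. The direction of the unbounded sides is a single valued parallel field near infinity, so the monodromy around $q_0$ takes $u$ to $u'$. That is,
\[
u'-u=\pm k\det(v,u)\,v,
\]
where $v$ is the primitive invariant vector. Hence the lattice length of each side of $\operatorname{Conv}(Gu)$ is $k$ times its lattice height.

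The vector $u$ is primitive and lies on a mirror of the square or hexagonal lattice. The possible pairs (length, height) are $(1,1)$ and $(3,1)$ for $m=3$, $(1,1)$ and $(2,1)$ for $m=4$, and $(1,1)$ and $(1,3)$ for $m=6$. It follows that $\operatorname{Conv}(Gu)\cong P$. Also $1/2m=|\det(u,p)|=bk/2$, so $b=1/r$.

Thus $B(r\vt)$ is glued from the same $2m$ half-strips, with the same monodromies, as the manifold in the statement. The two are therefore isomorphic. In particular $B(r\vt)\sim\CPS$, so $(H,r\vt)\cong(H_{\CPS},\eta_{\CPS})$. By \eqref{eq:limit} and Proposition \ref{prop:torelli}, $B_\infty\cong B(r\vt)$.
\end{proof}

\begin{rmk}\label{rmk:LLL}
Let $Y_0=\bP^1\times\bP^1$. If $D_0$ is the toric boundary, two opposite nodes of $\CPS$ give a class of period $2=|\eta(T)|/2$. If $D_0$ is irreducible, as in \cite{LLL2}, then $r=1$ and all limit periods are integer multiples of $\eta(T)$. So the limit computed there belongs to a different complex from the one in Theorem \ref{thm:regular}.
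\end{rmk}

\begin{prop}\label{prop:counter}
Let $Y_0$ be the Hirzebruch surface $\mathbb F_2$, with its toric boundary. Then $B_\infty$ is not isomorphic to $\CPS$ for any position of the nodes in the interiors of their sides of $P$.
\end{prop}

\begin{proof}
The two nodes on the long side of the triangle $P$ give a root of period zero. This root and $T$ generate $H$. By \eqref{eq:limit}, $B_\infty$ is, up to scale, the base of the fibrewise compactification of $q=z+z^{-1}+w+w^{-1}$, with $\Theta=(2\pi i)^{-2}\dd z\wedge\dd w/zw$. This is the surface studied in \cite{LLL2}. It has an $I_2$ fibre over $0$ and $I_1$ fibres over $\pm4$.

For small $q>0$, the thimble of the critical point $(1,-1)$ lies in $\{z>0,\ |w|=1\}$, where $\re\Theta$ vanishes. So the straight segment $[0,4]$ is part of the invariant line of the double node, and it ends at a simple node.

In $\CPS$, a double node must lie on the long side of $P$. Its invariant line leaves $P$ at the ends of that side and does not return, so it meets no other node.
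\end{proof}

A toric degeneration with this complex is
\[
\{x_1x_2=x_3^2-t^2x_4^2,\quad x_3x_4=t(x_5+f)\}\subset\bP(1,1,1,1,2),
\]
with divisor $\{x_5=0\}$, where $f$ is a general quadric in $x_1,\dots,x_4$.

\section{Degenerations of K3 Surfaces}\label{sec:K3}

\subsection{Kulikov models}\label{sec:kulikov}
Let $\cX$ be a type III Kulikov model. Its dual complex is a sphere glued from unimodular triangles. The germ at a vertex is the cone $C$ of \S\ref{sec:cps} for the corresponding normalized component and its cycle of double curves; here the $d_k$ may be negative. See \cite{EF,ABE}. Choose a toric model for each component and split the vertices accordingly. We denote the resulting nodal sphere by $\Gamma(\cX)$.

By \cite{FS}, the logarithm of the monodromy has the form
\[
N(x)=(x\cdot F)\lambda-(x\cdot\lambda)F .
\]
Here $F$ is the primitive isotropic class of the vanishing torus, $\lambda\in H=F^\perp/\Z F$, and $\lambda^2$ is the number of triple points. A base change of order $m$ has a standard Kulikov resolution, for which $\lambda$ and the dual complex are multiplied by $m$ \cite{Fr1}. We need two further known results.

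\begin{thm}\label{thm:known}
{\rm(i) (\cite[Theorem 0.6]{FS})} Suppose that the classes $\lambda$ of two type III Kulikov models have the same square and the same divisibility. Then their central fibres are connected by topologically trivial deformations and elementary modifications of types I and II.

{\rm(ii) (\cite{EF,AET})} Let $B$ be an integral affine sphere with $24$ simple nodes, triangulated by unimodular lattice triangles, with the nodes among the vertices. Then $B$ is the dual complex of a Kulikov model. There is a diffeomorphism from an almost toric manifold over $B$ to the general fibre that takes the fibre class to $F$ and the symplectic class to $\lambda$ modulo $F$.
\end{thm}

The next two lemmas put the dictionary between flops and slides (cf.\ \cite{EF,ABE}) in the form we need.

\begin{lem}\label{lem:kulikov}
Up to $\sim$, the sphere $\Gamma(\cX)$ depends only on the square and the divisibility of $\lambda$.
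\end{lem}

\begin{proof}
Any two toric models of a pair are related by toric blow-ups and elementary transformations \cite[Proposition 3.27]{HK}. An elementary transformation replaces a blow-up on a ray $w$ by a blow-up on $-w$, which slides one node through the vertex. So the choice of toric models does not matter.

It remains to check the operations in Theorem \ref{thm:known}(i). Deformations of a pair are realized by moving the centres of the blow-ups in a toric model \cite{GHK2}, so they do not change $\Gamma$. A modification of type II blows corners up and down, and changes only the triangulation. A modification of type I contracts an exceptional curve meeting a double curve, and blows up a point of that double curve on the other side. Choose toric models for the blown-down components, and use the induced models for their blow-ups. Then the modification slides one node along the corresponding edge.
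\end{proof}

\begin{lem}\label{lem:toric}
Let $B$ be the dual intersection complex \cite{GS} of a toric degeneration with smooth K3 general fibre. After a base change of some order $m$, there is a Kulikov resolution $\cX$ with $\Gamma(\cX)\sim mB$.
\end{lem}

\begin{proof}
Near a point in the interior of a double curve, the family is $xy=t^\ell f(z,t)$ with $f(z,0)\not\equiv0$. The multiplicity of the node on the dual edge is the total number of zeros of the functions $f(z,0)$ on that curve. After a base change, near each zero we may assume $f=\prod_{j=1}^k(z-c_j(t))$. The $c_j(t)$ are distinct for $t\ne0$, because the general fibre is smooth.

After a further base change, choose a simplicial unimodular triangulation refining the cells of $mB$. It defines a crepant toroidal resolution away from these zeros. Near a zero, list the factors of $t^\ell f$ as $g_1,\dots,g_{k+\ell}$, with the factors $t$ last. The charts
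\[
x_jy_j=g_j,\qquad x=x_jg_1\cdots g_{j-1},\qquad y=y_jg_{j+1}\cdots g_{k+\ell}
\]
extend the resolution, keeping it crepant and semistable.

The new central fibre differs from a union of toric surfaces only by $k$ boundary blow-ups, for each zero, on the component at one end of the edge. So $\Gamma(\cX)$ is $mB$ with the nodes moved along their edges.
\end{proof}

\subsection{Proof of Theorem \ref{thm:K3}}
A base change of order $m$ multiplies $B_t$ by $m$. By Lemma \ref{lem:toric}, we may therefore assume that $\cX$ is a Kulikov model. For small $t\ne0$, the special Lagrangian fibration with fibre class $F$ exists by \cite[Chapter 4]{OO}.

\smallskip
\noindent{\bf (A) The limit.}
We recall its computation; compare \cite{OO}. Since $c_1(L)$ is invariant under monodromy, $L\cdot F=L\cdot\lambda=0$. By the nilpotent orbit theorem, $[\Omega_t]=\exp\bigl(\frac{\log t}{2\pi i}N\bigr)\psi(t)$, where $\psi$ is holomorphic at $0$ and $\psi\cdot F=1$. Modulo $F$ we have $N\psi\equiv\lambda$ and $N^2\psi\equiv0$. Hence
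\[
\eta_t:=\frac{2\pi}{|\log|t||}[\im\Omega_t]\longrightarrow\lambda\quad\text{in }H\otimes\R .
\]
Modulo $F$, the rescaled rotation \eqref{eq:rot} has class $\vt_t=\eta_t+i\sqrt{\eta_t^2/L^2}\;L$.

The rotated surface need not have a section. However, adding to $\Theta$ the pull-back of a complex $2$-form on the base gives another elliptic K3 surface with the same forms $\theta_\gamma$; see \cite{GW}. In this way we can make $[\Theta]$ orthogonal to an integral class of degree one on the fibres, and then there is a section. So $B_t\cong B(\vt_t)$, and the limit is
\[
B_\infty=B(\vt_\infty),\qquad \vt_\infty=\lambda+i\sqrt{\lambda^2/L^2}\;L\in\cP_\lambda .
\]

\noindent{\bf (B) The comparison.}
Choose $\vt\in\cP_\lambda\setminus Z_1$. By Theorem \ref{thm:slice}, $B(\vt)\slides B_\infty$. It remains to show that $\Gamma(\cX)\sim B(\vt)$.

The form $\re\Theta_\vt$ has integral class, so it is the normalized curvature of a unitary connection on a line bundle. The holonomies along fibre loops define the coordinates $x_\gamma$ modulo $\Z$. Thus $B(\vt)$ has an atlas with transition maps in $\mathrm{SL}_2(\Z)\ltimes\Z^2$. In this atlas the invariant lines of the $24$ nodes are rational, being the fixed lines of the local holonomies.

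Slide each node a short distance to a rational point, and call the result $B'$. It has a rational triangulation with the nodes among the vertices. After scaling by a suitable integer $m$ and refining, $mB'$ satisfies the hypotheses of Theorem \ref{thm:known}(ii). Let $\cX'$ be the resulting Kulikov model.

The symplectic class of an almost toric manifold, modulo the fibre class, depends only on the base and is unchanged by slides \cite{Sym}. Since $(S_\vt,\re\Theta_\vt)$ is almost toric over $B(\vt)$, the monodromy class of $\cX'$ is isometric to $m\lambda$. The same holds for the standard resolution of the order $m$ base change of $\cX$. Lemma \ref{lem:kulikov} gives $m\Gamma(\cX)\sim\Gamma(\cX')\sim mB'$. Therefore
\[
\Gamma(\cX)\sim B'\sim B(\vt)\slides B_\infty .\qed
\]

\appendix
\section{The proof of Lemma \ref{lem:local}}\label{app}

(i) Choose a basis $\gamma_1,\gamma_2$ of fibre cycles, with $\gamma_1$ invariant up to sign if the monodromy has infinite order. Write $\theta_j=\theta_{\gamma_j}$ and $\tau=\theta_2/\theta_1$, with $\im\tau>0$. By Kodaira's classification \cite{Kod}, on a sector,
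\[
\theta_1=t^{\beta-1}(c_0+o(1))\,\dd t,\qquad c_0\ne0,\quad0<\beta\le1 .
\]
Moreover, either $\tau-\frac n{2\pi i}\log t$ is holomorphic for some $n>0$, or $\tau$ is a convergent power series in a fractional power of $t$ with $\im\tau(0)>0$.

Put $z_j=\int_0^t\theta_j$. These functions transform linearly under monodromy, so the equations $\re\dd z_j(E_p)=\re z_j$ define a single valued vector field $E_p$. The first equation gives $\dd z_1(E_p)=z_1+i\mu$ with $\mu$ real. The second gives
\[
\mu\im\tau=\re(\tau z_1-z_2)=\re\int_0^tz_1\,\dd\tau .
\]
In the logarithmic case, the integral is $O(|z_1|)$ and $\im\tau\to\infty$. In the other case, the integral is $o(|z_1|)$. So $\mu=o(|z_1|)$, and $\dd t(E_p)=(\beta^{-1}+o(1))\,t$.

Over a small disc, $\re\Theta$ is exact, because the second homology is spanned by holomorphic curves. The radiant field of any primitive differs from $E_p$ by a parallel field. Such a field is zero unless the fibre is smooth or of type $I_k$. In those cases it corresponds to a class in $H^1$ of the preimage of the disc, and we remove it by adding a closed form to the primitive.

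(ii) Choose $\gamma_1$ invariant at infinity, and choose $t$ so that $\tau=d\cdot\zeta$. Since $\Theta$ has simple poles, $\theta_1=(A+O(t))\,\dd\zeta$ for a suitable orientation of $\gamma_1$. Integrating $\theta_1$ and $\theta_2=\tau\theta_1$ gives the formulas for $x$ and $y$. The substitution $\zeta\mapsto\zeta+1$ gives the holonomy \eqref{eq:g}. Finally, the identity
\[
(\re A\zeta)^2-\re A\cdot\re(A\zeta^2)=|A|^2(\im\zeta)^2
\]
shows that $h=d\,|A|^2(\im\zeta)^2+o(1)$, which tends to $+\infty$. \qed

\end{document}
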